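\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\bfA}{\mathbf{A}}
\newcommand{\bfM}{\mathbf{M}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfb}{\mathfrak{b}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfq}{\mathfrak{q}}
\newcommand{\ol}{\overline}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
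\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Irreducibility of $\ell$-modular parabolic induction]{Multiplicative invariants and irreducibility of $\ell$-modular parabolic induction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we give a necessary and sufficient condition for the irreducibility of the parabolic induction of a cuspidal representation, for every connected reductive $p$-adic group and over an algebraically closed field of any characteristic $\ell\neq p$.
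Besides the irreducibility in corank one, the condition asks that a ring of multiplicative invariants be regular.
As an application, we determine all irreducible $\ell$-modular principal series of split groups.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:Intro}

Let $G$ be the group of rational points of a connected reductive group over a non-archimedean local field $F$, whose residue field has characteristic $p$ and order $q$.
We consider smooth representations of $G$ over an algebraically closed field $k$ of characteristic $\ell\neq p$.
Every irreducible one embeds into the parabolic induction $i_{P}^{G}\sigma$ of an irreducible cuspidal representation $\sigma$ of a Levi subgroup $M$.
The first question in their classification is therefore to decide when $i_{P}^{G}\sigma$ is itself irreducible.

For complex representations, the answer is known.
Principal series were treated by Muller \cite{Mul}, and by Kato \cite{Kat} in the language of affine Hecke algebras.
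The unitary case is governed by the Knapp--Stein dimension theorem of Silberger \cite{Sil}, and a criterion for arbitrary $\sigma$ was given by Luo \cite{Luo}.
It can be stated as follows: $i_{P}^{G}\sigma$ is irreducible exactly when all the corank one inductions of $\sigma$ are irreducible and the stabilizer of $\sigma$ in the Weyl group is generated by reflections.

The situation for $\ell>0$ is different.
There is no notion of unitarity, cuspidal representations need not be projective modulo the center, and $i_{P}^{G}\sigma$ may have cuspidal subquotients, which no Jacquet functor detects.
The question has been answered for $\GL_{n}$ by Vign\'eras \cite{Vig96,Vig98}, for its inner forms by M\'inguez--S\'echerre \cite{MS}, and for some groups of rank one \cite{Kur,HV}.
Dat \cite{Dat} constructed intertwining operators and studied the irreducibility for $\sigma$ in general position.
To our knowledge, however, no criterion has been available for a general group.
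The purpose of this paper is to establish one, with no restriction on $G$, $F$, $\sigma$ or $\ell$.
Two examples indicate what it should look like.

The first example is $G=\GL_{n}(F)$.
Let $\nu$ be the normalized absolute value of $F$, viewed as a $k$-valued character.
According to Vign\'eras, the principal series $\chi_{1}\times\cdots\times\chi_{n}$ is irreducible if and only if $\chi_{i}\chi_{j}^{-1}\neq\nu$ for all $i\neq j$.
This is word for word the statement in characteristic zero.

The second example is $G=\SL_{\ell}(F)$, where $\ell>0$ does not divide $q-1$.
Let us induce the trivial character of the diagonal torus.
All the corank one inductions are irreducible, and the stabilizer is the whole Weyl group.
Thus the criterion in characteristic zero predicts an irreducible representation.
On the other hand, the trivial character is the reduction of the $\ell$-adic character
\[
\diag(t_{1},\ldots,t_{\ell})\mapsto\prod_{i=1}^{\ell}\zeta^{i\cdot\val(t_{i})},
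\]
where $\zeta$ is a primitive $\ell$-th root of unity, and the induction of the latter is reducible \cite{Key}.
Hence the prediction is wrong.

To account for the second example, we need an integral structure.
Let $W_{\sigma}$ be the stabilizer of $\sigma$ in $N_{G}(M)/M$.
Let $M^{1}$ be the subgroup of $M$ on which all rational characters have absolute value one, and let $M_{\sigma}$ be the stabilizer in $M$ of the isomorphism class of an irreducible constituent of $\sigma|_{M^{1}}$.
Then $W_{\sigma}$ acts faithfully on the lattice $\Lambda_{\sigma}:=M_{\sigma}/M^{1}$ (see Section \ref{subsec:lattice}).
We write $Y_{\sigma}$ for the subgroup of the dual lattice $\Lambda_{\sigma}^{\vee}$ generated by the primitive vectors $\beta$ such that $s(\beta)=-\beta$ for some reflection $s\in W_{\sigma}$.
Our main result reads as follows.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:main-intro}
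Let $P$ be a parabolic subgroup of $G$ with Levi factor $M$, and let $\sigma$ be an irreducible cuspidal $k$-representation of $M$.
Then $i_{P}^{G}\sigma$ is irreducible if and only if the following three conditions hold.
\begin{itemize}
\item[(I)]
For every Levi subgroup $L$ of $G$ containing $M$ as a maximal proper Levi subgroup, $i_{P\cap L}^{L}\sigma$ is irreducible.
\item[(II)]
The group $W_{\sigma}$ is generated by reflections.
\item[(III)]
The group $\Lambda_{\sigma}^{\vee}/Y_{\sigma}$ has no $\ell$-torsion.
\end{itemize}
\end{thm}

We do not assume that $\sigma$ is supercuspidal or that it lifts to characteristic zero.
As in the complex case, the reducibility points in corank one are an input of the criterion, and we do not determine them in general.
For principal series of split groups they are known, and the criterion becomes explicit.

\begin{thm}[Theorem \ref{thm:ps} and Corollary \ref{cor:lift}]\label{thm:ps-intro}
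Assume that $G$ is split, with Borel subgroup $B$, split maximal torus $\bfT$ and root system $\Phi$.
For a smooth character $\chi\colon\bfT(F)\to k^{\times}$, put $\Phi_{\chi}:=\{\alpha\in\Phi\mid\chi\circ\alpha^{\vee}=1\}$.
Then $i_{B}^{G}\chi$ is irreducible if and only if
\begin{itemize}
\item[(a)] $\chi\circ\alpha^{\vee}\neq\nu$ for every $\alpha\in\Phi$,
\item[(b)] $W_{\chi}$ is generated by the reflections $s_{\alpha}$ with $\alpha\in\Phi_{\chi}$, and
\item[(c)] $X^{\ast}(\bfT)/\Z\Phi_{\chi}$ has no $\ell$-torsion.
\end{itemize}
When $k=\ol{\mathbb{F}}_{\ell}$, this holds if and only if every $\ell$-adic lift of $\chi$ induces irreducibly.
\end{thm}

For symplectic and split odd orthogonal groups, conditions (II) and (III) are automatic for every cuspidal $\sigma$ (see Corollary \ref{cor:classical}).

Let us describe how Theorem \ref{thm:main-intro} is proved.
Let $\mcO$ be the completion of the group algebra $k[\Lambda_{\sigma}]$ at its augmentation ideal, and put $\mcZ:=\mcO^{W_{\sigma}}$.
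Conditions (II) and (III) together mean that the local ring $\mcZ$ is regular (Proposition \ref{prop:regular}).
We deform $\sigma$ over $\mcO$ by twisting, and we let $\Pi_{P}$ be the induction of this deformation.
We say that $\Pi_{P}$ \emph{descends} if it is obtained by extension of scalars from a representation over $\mcZ$.
The Bruhat filtration of the Jacquet module of $\Pi_{P}$ gives an upper bound for certain spaces of homomorphisms, and this bound has the following consequence.

\begin{prop}[Proposition \ref{prop:count}]\label{prop:count-intro}
If $\Pi_{P}$ descends, then $\mcZ$ is regular and $\End_{G}(i_{P}^{G}\sigma)=k$.
\end{prop}

When $i_{P}^{G}\sigma$ is irreducible, $\Pi_{P}$ descends by the trace argument of Carayol \cite{Car}.
This proves that our conditions are necessary.
Conversely, under condition (I), every nonzero subrepresentation of $i_{P}^{G}\sigma$ contains the image of a nonzero endomorphism.
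In this way we never have to locate the cuspidal subquotients, and it only remains to show the following.

\begin{prop}[Proposition \ref{prop:descent}]\label{prop:descent-intro}
If \textup{(I)} holds and $\mcZ$ is regular, then $\Pi_{P}$ descends.
\end{prop}

The obstruction to the descent is a class in the Brauer group of the fraction field of $\mcZ$.
The necessity part, applied to the Levi subgroups in (I), shows that this class is unramified in codimension one.
It then vanishes by the purity of the Brauer group.

The study of $i_{P}^{G}\sigma$ through the endomorphisms of a universal unramified twist goes back to Bernstein \cite{Ber}.
Over the complex numbers, Heiermann \cite{Hei} and Solleveld \cite{Sol} described these endomorphisms by means of Harish-Chandra's $\mu$-function.
Our argument uses neither the $\mu$-function nor the theory of types, and it is also valid for $\ell=0$.
The invariant theory which we need is a local and modular variant of results of Serre \cite{Ser}, Steinberg \cite{Ste1,Ste2} and Lorenz \cite{Lor}.

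\subsection*{Notations and conventions}

We fix a square root of $q$ in $k$ to normalize the parabolic functors.
When $\ell=0$, every positive integer is regarded as prime to $\ell$, and conditions on $\ell$-torsion are empty.

Algebraic groups over $F$ are denoted by bold letters, and their groups of $F$-points by the corresponding italic letters.
All representations are smooth.
Irreducible $k$-representations of $G$ are admissible and satisfy Schur's lemma \cite[II.2.8]{Vig96}.
A representation is called cuspidal if all its proper Jacquet modules vanish.
By a \emph{level}, we mean an open pro-$p$ subgroup $U$ of $G$.
We write $e_{U}$ for the associated idempotent, and $\mcH(G,U)$ for the Hecke algebra of $U$ over $k$.

For a lattice $\Lambda$, we put $\Lambda^{\vee}:=\Hom(\Lambda,\Z)$ and $\Lambda_{\Q}:=\Lambda\otimes_{\Z}\Q$, and similarly for $\Lambda_{\R}$.
A \emph{reflection} is an automorphism of finite order whose fixed space in $\Lambda_{\R}$ is a hyperplane.
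A finite group of automorphisms preserves an inner product on $\Lambda_{\R}$.
Hence a reflection $s$ in such a group has order two, and it is determined by its fixed hyperplane as well as by the line $(s-1)\Lambda_{\R}$.

\section{Universal twist and multiplicative invariants}\label{sec:twist}

In this section, we construct the deformation of $\sigma$ and study the ring over which it is defined.

\subsection{Parabolic induction}\label{subsec:induction}

We fix a Levi subgroup $M$ of $G$ and put $W(M):=N_{G}(M)/M$.
Let $\mcP(M)$ be the set of parabolic subgroups with Levi factor $M$.
For $P\in\mcP(M)$, we write $i_{P}^{G}$ and $r_{P}^{G}$ for the normalized induction and Jacquet functors.
For a representation $X$ of $M$ and $w\in N_{G}(M)$, we let ${}^{w}X$ be the space $X$ on which $m$ acts through $w^{-1}mw$.
Up to isomorphism, it depends only on the image of $w$ in $W(M)$, and we have $i_{P}^{G}({}^{w}X)\cong i_{w^{-1}Pw}^{G}X$.
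We will use the following facts.

\begin{itemize}
\item[(P1)]
The functors $i_{P}^{G}$ and $r_{P}^{G}$ are exact and transitive, commute with direct sums, and $r_{P}^{G}$ is left adjoint to $i_{P}^{G}$ \cite[II.2.1]{Vig96}.
For a level $U$, we have $(i_{P}^{G}X)^{U}\cong\bigoplus_{g}X^{U_{g}}$, where $g$ runs over the finite set $P\backslash G/U$ and $U_{g}$ is the image of $P\cap gUg^{-1}$ in $M$.
In particular, $i_{P}^{G}$ is faithful and commutes with extension of scalars.
\item[(P2)]
(Geometric lemma; \cite[2.12]{BZ} and \cite[II.2.19]{Vig96}.)
If $X$ is cuspidal and $P,Q\in\mcP(M)$, then $r_{Q}^{G}i_{P}^{G}X$ has a filtration, functorial in $X$, whose graded pieces are ${}^{w}X$ for $w\in W(M)$, each taken once.
\item[(P3)]
(Second adjointness; \cite[Corollary 1.3]{DHKM}.)
If $\ol{P}$ is opposite to $P$, then $i_{\ol{P}}^{G}$ is left adjoint to $r_{P}^{G}$.
\end{itemize}
Note that, by (P1), the functor $r_{P}^{G}$ does not kill any nonzero subrepresentation of $i_{P}^{G}X$.

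Let $\bfA$ be the maximal split central torus of $\bfM$, and put $\mfa:=X_{\ast}(\bfA)_{\R}$.
As $\bfM$ is the centralizer of $\bfA$, the group $W(M)$ acts faithfully on $\mfa$.
Let $\mcL(M)$ be the set of Levi subgroups of $G$ containing $M$ as a maximal proper Levi subgroup.
Recall that $\mcL(M)$ is in bijection with the set of hyperplanes in $\mfa$ defined by the roots of $\bfA$ in $\G$, and that $\mcP(M)$ is in bijection with the set of chambers of this arrangement.
Suppose that the chambers of $P$ and $Q$ are adjacent along the hyperplane of $L$.
Then $P$ and $Q$ lie in a common parabolic subgroup $P'$ with Levi factor $L$, and we have
\begin{equation}\label{eq:stages}
i_{P}^{G}\cong i_{P'}^{G}\circ i_{P\cap L}^{L},\qquad
i_{Q}^{G}\cong i_{P'}^{G}\circ i_{Q\cap L}^{L}.
\end{equation}

\begin{lem}\label{lem:reflection}
For every reflection $s\in W(M)$, there exists $L\in\mcL(M)$ such that $N_{L}(M)/M=\{1,s\}$.
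\end{lem}

\begin{proof}
The fixed hyperplane of $s$ comes from a subtorus of $\bfA$ of codimension one.
Its centralizer $L$ is a Levi subgroup containing $M$ and a representative of $s$.
Thus $L\neq M$, and so $L\in\mcL(M)$.
Every element of $N_{L}(M)/M$ fixes the same hyperplane pointwise, hence is $1$ or $s$.
\end{proof}

\subsection{The lattice of a cuspidal representation}\label{subsec:lattice}

Let $M^{1}$ be as in Section \ref{sec:Intro}.
It contains all compact subgroups and all unipotent radicals of parabolic subgroups of $M$.
The quotient $M/M^{1}$ is a lattice in $\mfa$, in which the image of $A$ has finite index.

From now on, we fix an irreducible cuspidal $k$-representation $\sigma$ of $M$.
Since $A$ acts on $\sigma$ by a character $\omega_{\sigma}$, Clifford theory shows that $\sigma|_{M^{1}}$ is semisimple of finite length.
Let $\sigma_{1}$ be one of its isotypic components, and let $M_{\sigma}\supset AM^{1}$ be the stabilizer of $\sigma_{1}$ in $M$.
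Then $\sigma_{1}$ is an irreducible representation of $M_{\sigma}$, and $\sigma\cong\Ind_{M_{\sigma}}^{M}\sigma_{1}$.
As $M/M^{1}$ is abelian, $M_{\sigma}$ does not depend on the choice of $\sigma_{1}$.
We put
\[
\Lambda=\Lambda_{\sigma}:=M_{\sigma}/M^{1},\qquad
W=W_{\sigma}:=\{w\in W(M)\mid{}^{w}\sigma\cong\sigma\},\qquad
n:=\#W.
\]
Representatives of elements of $W$ normalize $M_{\sigma}$, so $W$ acts faithfully on $\Lambda$.

We write $\{e^{\lambda}\}_{\lambda\in\Lambda}$ for the standard basis of $k[\Lambda]$.
Let $\mcO$ be the completion of $k[\Lambda]$ at the augmentation ideal.
This is a power series ring over $k$; we let $\mfm$ be its maximal ideal and $\mcK$ its fraction field.
We put
\[
\mcZ:=\mcO^{W},\qquad\mfn:=\mfm\cap\mcZ.
\]
The ring $k[\Lambda]$ is finite over the finitely generated algebra $k[\Lambda]^{W}$.
The augmentation ideal is $W$-stable, so it is the only prime above its contraction to $k[\Lambda]^{W}$.
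Since invariants commute with flat base change, $\mcZ$ is the completion of $k[\Lambda]^{W}$ at this contraction.
Thus $\mcZ$ is a normal complete noetherian local domain with residue field $k$ and fraction field $\mcK^{W}$, and $\mcO$ is a finite $\mcZ$-module of rank $n$.

\subsection{Universal twist}\label{subsec:universal}

\begin{defn}
A \emph{family} of representations of $G$ is a smooth $\mcO[G]$-module $\Pi$ such that $\Pi^{U}$ is finite free over $\mcO$ for every level $U$.
We put $\Pi_{\mcK}:=\mcK\otimes_{\mcO}\Pi$, and we call $\Pi/\mfm\Pi$ the \emph{reduction} of $\Pi$.
\end{defn}

Let $\psi\colon M_{\sigma}\to\Lambda\to\mcO^{\times}$ be the tautological character, and let $\mcO(\psi)$ be the module $\mcO$ on which $M_{\sigma}$ acts through $\psi$.
We define
\[
\Sigma:=\Ind_{M_{\sigma}}^{M}\bigl(\sigma_{1}\otimes_{k}\mcO(\psi)\bigr).
\]
Since $\psi$ is invariant under conjugation by $M$, the isomorphism class of $\Sigma$ is independent of the choice of $\sigma_{1}$.
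The restriction of $\Sigma$ to $M^{1}$ is $\sigma\otimes_{k}\mcO$.
Hence $\Sigma$ is cuspidal, and it is a family of representations of $M$.
Its reduction is $\sigma$.

\begin{lem}\label{lem:Sigma}
\begin{enumerate}
\item
For every $w\in W$, there is a $w$-semilinear $M$-equivariant bijection ${}^{w}\Sigma\to\Sigma$.
\item
For every $\mfm$-primary ideal $\mfb$ of $\mcO$, we have $\dim_{k}\Hom_{M}(\Sigma/\mfb\Sigma,\sigma)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The module ${}^{w}\Sigma$ is induced from ${}^{w}\sigma_{1}\otimes\mcO(\psi\circ w^{-1})$.
The map $\mathrm{id}\otimes w$ identifies the latter with ${}^{w}\sigma_{1}\otimes\mcO(\psi)$.
As ${}^{w}\sigma_{1}$ is an isotypic component of ${}^{w}\sigma\cong\sigma$, this module induces to $\Sigma$.

(2) Put $E:=\End_{M^{1}}(\sigma_{1})$.
This is a matrix algebra $\Mat_{m}(k)$, on which $\Lambda$ acts by conjugation with $E^{\Lambda}=k$.
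Frobenius reciprocity gives
\[
\Hom_{M}(\Sigma/\mfb\Sigma,\sigma)
=\Hom_{M_{\sigma}}(\sigma_{1}\otimes\mcO(\psi)/\mfb,\sigma_{1})
=\Hom_{\Lambda}(\mcO/\mfb,E).
\]
By the Skolem--Noether theorem, $\lambda\in\Lambda$ acts on $E$ as the conjugation by some $u_{\lambda}\in\GL_{m}(k)$.
The commutator of $u_{\lambda}$ and $u_{\mu}$ is a scalar of determinant one.
It is therefore an $m'$-th root of unity, where $m'$ is the prime-to-$\ell$ part of $m$.
Thus $u_{\lambda}^{m'}$ belongs to $E^{\Lambda}=k$.
This shows that $\Lambda$ acts on $E$ through $\Lambda/m'\Lambda$, hence semisimply.
On the other hand, $\mcO/\mfb$ is a local quotient ring of $k[\Lambda]$, so its largest semisimple quotient is the trivial module $\mcO/\mfm$.
We conclude that $\Hom_{\Lambda}(\mcO/\mfb,E)=E^{\Lambda}=k$.
\end{proof}

\begin{rem}
If $\ell$ does not divide $[M:M_{\sigma}]$, then $\Sigma$ is the completion of the usual universal unramified twist of $\sigma$.
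In general, we have to work with $\Lambda$ rather than $M/M^{1}$ in order to obtain Lemma \ref{lem:Sigma} (2).
\end{rem}

\subsection{Regularity of the ring of invariants}\label{subsec:invariants}

\begin{lem}\label{lem:inertia}
Let $\mfp$ be a prime of $\mcZ$ of height one, and let $V$ be a strict henselization of the discrete valuation ring $\mcZ_{\mfp}$.
Then $\mcO_{V}:=V\otimes_{\mcZ}\mcO$ is a finite product of local rings, and $W$ permutes its primitive idempotents transitively.
The stabilizer $I$ of a primitive idempotent is trivial or generated by one reflection.
\end{lem}

\begin{proof}
The algebra $\mcO_{V}$ is finite over the henselian ring $V$, so it is a product of local rings.
The sum over an orbit of primitive idempotents is a nonzero idempotent of $\mcO_{V}^{W}=V$, hence equals $1$.
This proves the transitivity.

Let $\ol{\kappa}$ be an algebraic closure of the residue field of $V$.
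Since that residue field is separably closed, the local factors of $\mcO_{V}$ correspond bijectively to the $\mcZ$-algebra homomorphisms $\mcO\to\ol{\kappa}$.
The kernel $\mfq$ of such a homomorphism lies above $\mfp$, so it has height one.
The corresponding stabilizer $I$ consists of the elements acting trivially on $\mcO/\mfq$.
In particular, $e^{w(\lambda)-\lambda}-1\in\mfq$ for all $w\in I$ and $\lambda\in\Lambda$.

If $\mu_{1},\mu_{2}\in\Lambda$ are linearly independent, then $\mcO/(e^{\mu_{1}}-1,e^{\mu_{2}}-1)$ is a completion of $k[\Lambda/\langle\mu_{1},\mu_{2}\rangle]$, and has dimension $\dim\mcO-2$.
Hence $\mfq$ cannot contain both $e^{\mu_{1}}-1$ and $e^{\mu_{2}}-1$.
Therefore the groups $(w-1)\Lambda$ for $w\in I$ lie on a single line, which proves the last assertion.
\end{proof}

For a reflection $s\in W$, let $\beta_{s}\in\Lambda^{\vee}$ be a primitive vector with $s(\beta_{s})=-\beta_{s}$; it is unique up to sign.
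We let $Y=Y_{\sigma}$ be the subgroup generated by all the $\beta_{s}$.

\begin{prop}\label{prop:regular}
The following are equivalent.
\begin{enumerate}
\item The $\mcZ$-module $\mcO$ is free.
\item The ring $\mcZ$ is regular.
\item The group $W$ is generated by reflections, and $\Lambda^{\vee}/Y$ has no $\ell$-torsion.
\end{enumerate}
\end{prop}

\begin{proof}
As $\mcO$ is regular and finite over $\mcZ$, the equivalence of (1) and (2) follows from \cite[Theorems 23.1 and 23.7]{Mat}.

We first check, following Serre \cite{Ser}, that (2) forces $W$ to be generated by reflections.
Let $W^{0}$ be the normal subgroup generated by the reflections in $W$.
With the notations of Lemma \ref{lem:inertia}, let $\varepsilon$ be a primitive idempotent with stabilizer $I$.
The $W$-algebra $\mcO_{V}$ is induced from the $I$-algebra $\varepsilon\mcO_{V}$, and $(\varepsilon\mcO_{V})^{I}\cong\mcO_{V}^{W}=V$.
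Since $I\subset W^{0}$, the algebra $V\otimes_{\mcZ}\mcO^{W^{0}}$ is a product of copies of $V$.
Thus the normal domain $\mcO^{W^{0}}$ is \'etale over $\mcZ$ in codimension one.
If $\mcZ$ is regular, it is \'etale everywhere by the purity of the branch locus \cite[X.3.1]{SGA1}.
As $\mcZ$ is strictly henselian, we get $\mcO^{W^{0}}=\mcZ$, that is, $W^{0}=W$.

We may now assume that $W$ is generated by reflections.
Since $\beta_{s}$ is primitive, there is an element $a_{s}\in\Lambda$ such that $s(\lambda)=\lambda-\langle\beta_{s},\lambda\rangle a_{s}$ for all $\lambda$.
The vectors $\pm a_{s}$ form a reduced root system with coroots $\pm\beta_{s}$ and Weyl group $W$.
We put
\[
\Lambda^{+}:=\{\lambda\in\Lambda_{\Q}\mid\langle Y,\lambda\rangle\subset\Z\},\qquad
\Gamma:=\Lambda^{+}/(\Lambda+\Lambda_{\Q}^{W}).
\]
Note that $W$ acts trivially on $\Lambda^{+}/\Lambda$.
We have
\[
\Gamma\cong\Coker(\Lambda\to Y^{\vee})\cong\Ext^{1}_{\Z}(\Lambda^{\vee}/Y,\Z),
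\]
so $\Gamma$ is dual to the torsion subgroup of $\Lambda^{\vee}/Y$.
It remains to show that $\mcZ$ is regular if and only if $c:=\#\Gamma$ is prime to $\ell$.

Suppose that $c$ is prime to $\ell$.
The simple coroots form a basis of $Y$, and we can choose $\lambda_{1},\ldots,\lambda_{t}\in c^{-1}\Lambda$ which restrict to the dual basis of $Y^{\vee}$.
The lattice $\Lambda':=\Lambda+\sum_{i}\Z\lambda_{i}$ is $W$-stable and equals $\Lambda'^{W}\oplus\bigoplus_{i}\Z\lambda_{i}$.
Since $[\Lambda':\Lambda]$ is prime to $\ell$, the map $k[\Lambda]\to k[\Lambda']$ is \'etale.
It induces a $W$-equivariant isomorphism between the completions at the augmentation ideals.
Hence $\mcZ$ is a completion of $k[\Lambda']^{W}$.
Let $S(\mu)$ be the sum of $e^{\mu'}$ over $\mu'\in W\mu$.
For $\mu\in\Lambda'^{W}$ and $n_{i}\geq0$, the product $e^{\mu}\prod_{i}S(\lambda_{i})^{n_{i}}$ equals $S(\mu+\sum_{i}n_{i}\lambda_{i})$ plus a combination of orbit sums of smaller dominant weights (cf.\ \cite[VI.3.4]{Bou}).
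Thus $k[\Lambda']^{W}$ is a polynomial ring over $k[\Lambda'^{W}]$, and $\mcZ$ is regular.

Conversely, suppose that $\mcZ$ is regular, and let $\lambda\in\Lambda^{+}$.
We consider the free $\mcO$-module $X:=\mcO e^{\lambda}$ of rank one, with the semilinear action of $W$ given by $w(e^{\lambda})=e^{w(\lambda)-\lambda}e^{\lambda}$.
The $\mcZ$-module $X^{W}$ is the kernel of a map between finite free modules, hence is reflexive.
It has rank one by Galois descent.
Since $\mcZ$ is factorial, we have $X^{W}=\mcZ ue^{\lambda}$ for some $u\in\mcO$.

We claim that $u$ is a unit.
Take $\mfp$, $V$, $\varepsilon$ and $I$ as above.
The coset $\lambda+\Lambda$ contains an $I$-fixed element $\lambda_{0}$, because each $\beta_{s}$ maps $\Lambda$ onto $\Z$.
Then $\sum_{w\in W/I}w(\varepsilon e^{\lambda_{0}})$ is a $W$-invariant generator of the $\mcO_{V}$-module $V\otimes_{\mcZ}X$.
As $(V\otimes_{\mcZ}X)^{W}=Vue^{\lambda}$, the element $u$ is invertible in $\mcO_{V}$.
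Every prime of $\mcO$ of height one lies above some $\mfp$, by the going-down theorem.
Hence $u$ belongs to no such prime, and the claim follows.

By flat base change, $X^{W}$ is generated over $\mcZ$ by the orbit sums $S(\mu)$ with $\mu\in\lambda+\Lambda$.
The claim shows that one of them does not lie in $\mfm X$.
In other words, $\lambda+\Lambda$ contains a $W$-orbit whose cardinality $d$ is prime to $\ell$.
The sum of the elements of this orbit belongs to $\Lambda_{\Q}^{W}\cap(d\lambda+\Lambda)$, so $d$ kills the class of $\lambda$ in $\Gamma$.
As $\lambda$ is arbitrary, $c$ is prime to $\ell$.
\end{proof}

\begin{rem}
The last step also shows that $\Gamma$ is killed by $\#W$.
Thus condition (III) of Theorem \ref{thm:main-intro} follows from (II) when $\ell$ does not divide $\#W_{\sigma}$.
\end{rem}

\subsection{A lemma on families}\label{subsec:families}

Assertion (3) below is the argument of Carayol \cite{Car}, adapted to smooth representations.

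\begin{lem}\label{lem:family}
Let $\Pi$ be a family of representations of $G$ whose reduction is irreducible.
\begin{enumerate}
\item
For every level $U$, the map $\mcO\otimes_{k}\mcH(G,U)\to\End_{\mcO}(\Pi^{U})$ is surjective.
The representation $\Pi_{\mcK}$ is irreducible over $\mcK$, and $\End_{\mcK[G]}(\Pi_{\mcK})=\mcK$.
\item
If $\Pi'$ is a family with $\Pi'_{\mcK}\cong\Pi_{\mcK}$, then $\Pi'\cong\Pi$.
\item
Suppose that $\Pi$ has a $w$-semilinear $G$-automorphism for every $w\in W$.
Then $\Pi\cong\mcO\otimes_{\mcZ}\Pi_{0}$ for some smooth $\mcZ[G]$-module $\Pi_{0}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The finite-dimensional $\mcH(G,U)$-module $\Pi^{U}/\mfm\Pi^{U}=(\Pi/\mfm\Pi)^{U}$ is zero or simple.
The surjectivity follows from Burnside's theorem and Nakayama's lemma.
Consequently $\Pi_{\mcK}^{U}$ is zero or absolutely simple for every $U$, which gives the remaining assertions.

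(2) We regard $\Pi'$ as a submodule of $\Pi_{\mcK}$.
Let $U$ be a level with $\Pi^{U}\neq0$.
By (1), $\Pi'^{U}$ is stable under $\End_{\mcO}(\Pi^{U})$, so it equals $J_{U}\Pi^{U}$ for a nonzero fractional ideal $J_{U}$.
Being a direct summand of the free module $\Pi'^{U}$, the ideal $J_{U}$ is principal.
For a level $U'\subset U$, applying $e_{U}$ gives $J_{U'}=J_{U}$.
Hence $\Pi'=J_{U}\Pi\cong\Pi$.

(3) Let $U$ be a level with $\Pi^{U}\neq0$, and let $\mcA_{U}$ be the image of $\mcZ\otimes_{k}\mcH(G,U)$ in $\End_{\mcO}(\Pi^{U})$.
An element of $\mcA_{U}$ commutes with the given semilinear automorphisms, so its trace lies in $\mcZ$.
By (1), we can find an $\mcO$-basis $\{h_{i}\}$ of $\End_{\mcO}(\Pi^{U})$ inside $\mcA_{U}$.
The matrix $(\tr(h_{i}h_{j}))_{i,j}$ has entries in $\mcZ$ and is invertible over $\mcO$, hence over $\mcZ$.
It follows that $\{h_{i}\}$ is a $\mcZ$-basis of $\mcA_{U}$, that is,
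\[
\mcO\otimes_{\mcZ}\mcA_{U}\cong\End_{\mcO}(\Pi^{U}).
\]
In particular, $\mcA_{U}/\mfn\mcA_{U}$ is a matrix algebra over $k$.
Since $\mcZ$ is complete, an idempotent of rank one of this algebra lifts to an idempotent $f\in\mcA_{U}$.
We write $f\Pi^{U}=\mcO v$.

For a level $U'\subset U$, the operator $f':=fe_{U}$ is an idempotent of $\mcA_{U'}$ with image $\mcO v$.
The map $\mcA_{U'}f'\to\Pi^{U'}$ given by $a\mapsto av$ induces an isomorphism
\[
\mcO\otimes_{\mcZ}\mcA_{U'}f'\cong\End_{\mcO}(\Pi^{U'})f'\cong\Pi^{U'}.
\]
Thus $\mcO\otimes_{\mcZ}\mcA_{U'}v\cong\Pi^{U'}$.
The union of the modules $\mcA_{U'}v$ is the $\mcZ[G]$-submodule generated by $v$, and we take it as $\Pi_{0}$.
\end{proof}

\section{Descent of the universal induced representation}\label{sec:descent}

For $P\in\mcP(M)$, we put $\Pi_{P}:=i_{P}^{G}\Sigma$.
By (P1), this is a family with reduction $i_{P}^{G}\sigma$.

\begin{defn}
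We say that $\Pi_{P}$ \emph{descends} if there is a smooth $\mcZ[G]$-module $\Pi_{0}$ such that $\Pi_{P}\cong\mcO\otimes_{\mcZ}\Pi_{0}$ as $\mcO[G]$-modules.
\end{defn}

Note that $\Lambda$, $\mcO$ and $\Sigma$ depend only on $M$ and $\sigma$.
When we replace $G$ with a Levi subgroup $L\supset M$, they are unchanged, while $W$ is replaced with its intersection with $N_{L}(M)/M$.

\subsection{Consequences of the Bruhat filtration}\label{subsec:Bruhat}

\begin{lem}\label{lem:Bruhat}
Let $P,Q\in\mcP(M)$.
\begin{enumerate}
\item
The representation $r_{Q}^{G}\Pi_{P,\mcK}$ has length $\#W(M)$ over $\mcK$, and the space $\Hom_{\mcK[G]}(\Pi_{P,\mcK},\Pi_{Q,\mcK})$ is one-dimensional over $\mcK$.
\item
We have $\dim_{k}\Hom_{G}(\Pi_{P}/\mfn\Pi_{P},i_{P}^{G}\sigma)\leq n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{lem:family} (1) for $M$, the representation $\Sigma_{\mcK}$ is irreducible and has only scalar endomorphisms.
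By (P2), the composition factors of $r_{Q}^{G}\Pi_{P,\mcK}$ are ${}^{w}\Sigma_{\mcK}$ for $w\in W(M)$.
An element $a\in A$ acts on ${}^{w}\Sigma_{\mcK}$ by $\omega_{\sigma}(w^{-1}aw)\psi(w^{-1}aw)$.
These characters of $A$ are pairwise distinct, since the $e^{\lambda}$ are linearly independent over $k$ and $W(M)$ acts faithfully on the image of $A$ in $\mfa$.
Hence $r_{Q}^{G}\Pi_{P,\mcK}$ is the direct sum of pairwise non-isomorphic representations ${}^{w}\Sigma_{\mcK}$.
We conclude by (P1).

(2) The ideal $\mfn\mcO$ is $\mfm$-primary.
By (P1) and (P2), the dimension in question is at most
\[
\sum_{w\in W(M)}\dim_{k}\Hom_{M}\bigl({}^{w}(\Sigma/\mfn\Sigma),\sigma\bigr).
\]
The representation ${}^{w}(\Sigma/\mfn\Sigma)$ has finite length, and all its composition factors are ${}^{w}\sigma$.
Thus the term of $w$ vanishes if $w\notin W$.
If $w\in W$, it equals $1$ by Lemma \ref{lem:Sigma} (2).
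\end{proof}

\begin{prop}\label{prop:count}
If $\Pi_{P}$ descends, then $\mcO$ is free over $\mcZ$, the ring $\mcZ$ is regular, and $\End_{G}(i_{P}^{G}\sigma)=k$.
\end{prop}

\begin{proof}
Put $g:=\dim_{k}\mcO/\mfn\mcO$, which is the minimal number of generators of the $\mcZ$-module $\mcO$.
As this module has rank $n$, we have $g\geq n$, with equality only if it is free.
If $\Pi_{P}\cong\mcO\otimes_{\mcZ}\Pi_{0}$, then $i_{P}^{G}\sigma\cong\Pi_{0}/\mfn\Pi_{0}$ and
\[
\Pi_{P}/\mfn\Pi_{P}\cong(\mcO/\mfn\mcO)\otimes_{k}(\Pi_{0}/\mfn\Pi_{0})\cong(i_{P}^{G}\sigma)^{\oplus g}.
\]
Lemma \ref{lem:Bruhat} (2) now gives $g\cdot\dim_{k}\End_{G}(i_{P}^{G}\sigma)\leq n$.
Hence $g=n$ and $\End_{G}(i_{P}^{G}\sigma)=k$.
The regularity follows from Proposition \ref{prop:regular}.
\end{proof}

\subsection{The case of irreducible reduction}\label{subsec:irreducible}

\begin{lem}\label{lem:indep}
If $i_{P}^{G}\sigma$ is irreducible, then $\Pi_{Q}\cong\Pi_{P}$ for every $Q\in\mcP(M)$.
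\end{lem}

\begin{proof}
By Lemma \ref{lem:Bruhat} (1), there is a nonzero map $\Pi_{Q,\mcK}\to\Pi_{P,\mcK}$.
It is surjective by Lemma \ref{lem:family} (1).
After applying $r_{Q}^{G}$, it becomes a surjection between representations of the same finite length.
Thus its kernel is a subrepresentation of $i_{Q}^{G}\Sigma_{\mcK}$ killed by $r_{Q}^{G}$, hence is zero.
The assertion follows from Lemma \ref{lem:family} (2).
\end{proof}

Applying this lemma to each $L\in\mcL(M)$, we see that condition (I) of Theorem \ref{thm:main-intro} does not depend on the choice of $P\in\mcP(M)$.

\begin{lem}\label{lem:Tw}
Assume \textup{(I)}, and let $P,Q\in\mcP(M)$.
\begin{enumerate}
\item
We have $\Pi_{Q}\cong\Pi_{P}$, and $i_{Q}^{G}({}^{w}\sigma)\cong i_{P}^{G}\sigma$ for every $w\in W(M)$.
\item
For every $w\in W$, there is a $w$-semilinear $G$-automorphism $T_{w}$ of $\Pi_{P}$.
\end{enumerate}
\end{lem}

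\begin{proof}
For the first isomorphism, we may assume that $P$ and $Q$ are adjacent along the hyperplane of some $L\in\mcL(M)$.
Then it follows from \eqref{eq:stages} and Lemma \ref{lem:indep} for $L$.
Reducing modulo $\mfm$, we get $i_{Q}^{G}({}^{w}\sigma)\cong i_{w^{-1}Qw}^{G}\sigma\cong i_{P}^{G}\sigma$.
For (2), we compose the isomorphisms $\Pi_{P}\cong\Pi_{w^{-1}Pw}\cong i_{P}^{G}({}^{w}\Sigma)$ with the map induced by that of Lemma \ref{lem:Sigma} (1).
\end{proof}

\begin{prop}\label{prop:necessary}
If $i_{P}^{G}\sigma$ is irreducible, then \textup{(I)} holds and $\Pi_{P}$ descends.
\end{prop}

\begin{proof}
Let $L\in\mcL(M)$, and choose $Q\in\mcP(M)$ whose chamber has the hyperplane of $L$ as a wall.
By Lemma \ref{lem:indep}, $i_{Q}^{G}\sigma$ is irreducible.
Since parabolic induction is exact and faithful, \eqref{eq:stages} shows that $i_{Q\cap L}^{L}\sigma$ is irreducible.
Thus (I) holds.
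Then $\Pi_{P}$ descends by Lemmas \ref{lem:Tw} (2) and \ref{lem:family} (3).
\end{proof}

\subsection{General case}\label{subsec:general}

Throughout this section, we assume (I) and write $\Pi$ for $\Pi_{P}$.
We fix operators $T_{w}$ as in Lemma \ref{lem:Tw} and put
\[
\mcD:=\sum_{w\in W}\mcK T_{w}\subset\End_{\mcK^{W}[G]}(\Pi_{\mcK}),\qquad
\mcE:=\{h\in\mcD\mid h(\Pi)\subset\Pi\}.
\]
By Lemma \ref{lem:Bruhat} (1), every $w$-semilinear $G$-endomorphism of $\Pi_{\mcK}$ belongs to $\mcK T_{w}$.
In particular, $T_{v}T_{w}\in\mcK^{\times}T_{vw}$.
Hence $\mcD$ is a nonzero quotient of a crossed product algebra for the Galois extension $\mcK/\mcK^{W}$.
As such an algebra is simple, $\mcD$ is a central simple $\mcK^{W}$-algebra of degree $n$.

If $\Pi^{U}\neq0$, the simple algebra $\mcD$ acts faithfully on $\Pi_{\mcK}^{U}$, so $\mcE$ embeds into $\End_{\mcZ}(\Pi^{U})$.
Thus $\mcE$ is a finite $\mcZ$-algebra.
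It contains $\mcO$ and the operators $T_{w}^{\pm1}$, so it is torsion-free of rank $n^{2}$.

\begin{lem}\label{lem:rank-one}
Let $s\in W$ be a reflection, and let $\mcO^{s}$ be the ring of $s$-invariants.
Then $\mcO$ is free of rank two over $\mcO^{s}$, and the inclusion $\mcO\subset\mcE$ extends to a ring homomorphism $\End_{\mcO^{s}}(\mcO)\to\mcE$.
\end{lem}

\begin{proof}
Take $L$ as in Lemma \ref{lem:reflection}, and $Q\in\mcP(M)$ whose chamber has the hyperplane of $L$ as a wall.
By (I), we may apply Propositions \ref{prop:necessary} and \ref{prop:count} to $L$.
They show that $\mcO$ is free over $\mcO^{s}$, and that $i_{Q\cap L}^{L}\Sigma$ is obtained by extension of scalars from $\mcO^{s}$.
By \eqref{eq:stages} and Lemma \ref{lem:Tw} (1), we get
\[
\Pi\cong\Pi_{Q}\cong\mcO\otimes_{\mcO^{s}}\Pi_{s}
\]
for a smooth $\mcO^{s}[G]$-module $\Pi_{s}$.
The algebra $\End_{\mcO^{s}}(\mcO)$ acts on the first factor.
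It is contained in $\End_{\mcK^{s}}(\mcK)=\mcK\oplus\mcK s$, and $s$ acts by an $s$-semilinear $G$-automorphism.
Hence this action is by elements of $\mcD$ preserving $\Pi$.
\end{proof}

\begin{prop}\label{prop:Azumaya}
For every prime $\mfp$ of $\mcZ$ of height one, $\mcE_{\mfp}$ is an Azumaya algebra over $\mcZ_{\mfp}$.
\end{prop}

\begin{proof}
Let $V$ be as in Lemma \ref{lem:inertia} and put $\mcE_{V}:=V\otimes_{\mcZ}\mcE$.
As $V$ is faithfully flat over $\mcZ_{\mfp}$, it suffices to show that $\mcE_{V}\cong\Mat_{n}(V)$.

Let $\varepsilon$ be a primitive idempotent of $\mcO_{V}$ with stabilizer $I$.
The $n/\#I$ primitive idempotents of $\mcO_{V}$ are orthogonal and have sum $1$.
They are conjugate in $\mcE_{V}$, since $T_{w}\varepsilon T_{w}^{-1}=w(\varepsilon)$.
Hence we have
\[
\mcE_{V}\cong\Mat_{n/\#I}(\varepsilon\mcE_{V}\varepsilon).
\]
Suppose that $I$ is nontrivial, so that $I=\{1,s\}$ for a reflection $s$.
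Then $\varepsilon$ belongs to $V\otimes_{\mcZ}\mcO^{s}$, which is the center of
\[
V\otimes_{\mcZ}\End_{\mcO^{s}}(\mcO)\cong\Mat_{2}(V\otimes_{\mcZ}\mcO^{s}).
\]
We multiply the matrix units of this algebra by $\varepsilon$ and send them to $\mcE_{V}$ by Lemma \ref{lem:rank-one}.
This gives a complete system of $2\times2$ matrix units in $\varepsilon\mcE_{V}\varepsilon$.

In either case, we obtain $\mcE_{V}\cong\Mat_{n}(V')$ for a finite torsion-free $V$-algebra $V'$.
Comparing ranks, we see that $V'$ has rank one.
Since $V$ is a discrete valuation ring, we get $V'=V$.
\end{proof}

We now invoke the purity of the Brauer group.
We only need it for rings containing a field, where it is due to Gabber.

\begin{thm}[{\cite[Theorem 1.2]{Ces}}]\label{thm:purity}
Let $X$ be a noetherian, integral, regular scheme with function field $K$.
Then $H^{2}_{\mathrm{et}}(X,\mathbb{G}_{\mathrm{m}})$ is the intersection, inside $H^{2}_{\mathrm{et}}(K,\mathbb{G}_{\mathrm{m}})$, of the groups $H^{2}_{\mathrm{et}}(\mcO_{X,x},\mathbb{G}_{\mathrm{m}})$ for the points $x$ of height one.
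\end{thm}

\begin{prop}\label{prop:descent}
If \textup{(I)} holds and $\mcZ$ is regular, then $\Pi$ descends.
\end{prop}

\begin{proof}
We may assume that $\Lambda\neq0$, as otherwise $\mcZ=\mcO$.
Below, $\mfp$ runs over the primes of $\mcZ$ of height one.

By Proposition \ref{prop:Azumaya} and Theorem \ref{thm:purity}, the Brauer class of $\mcD$ comes from $H^{2}_{\mathrm{et}}(\Spec\mcZ,\mathbb{G}_{\mathrm{m}})$.
This group vanishes because $\mcZ$ is strictly henselian.
Hence $\mcD\cong\End_{\mcK^{W}}(E)$ for a $\mcK^{W}$-vector space $E$ of dimension $n$.
Through $\mcK\subset\mcD$, the space $E$ is one-dimensional over $\mcK$.

We choose a nonzero $x\in E$, and let $N\subset E$ be the reflexive hull of the finite $\mcO$-module $\mcE x$.
As $\mcO$ is factorial, we have $N\cong\mcO$.
By Proposition \ref{prop:regular}, $N$ is free of rank $n$ over $\mcZ$.
Since $\mcO_{\mfp}$ is a Dedekind domain, we have $N_{\mfp}=\mcE_{\mfp}x$.
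Thus we get an inclusion $\mcE_{\mfp}\subset\End_{\mcZ_{\mfp}}(N_{\mfp})$ of Azumaya algebras of the same rank.
Modulo $\mfp$, it is a homomorphism between central simple algebras of the same dimension, so it is an equality by Nakayama's lemma.

It follows that the subalgebra $\End_{\mcZ}(N)$ of $\mcD$ preserves $\Pi^{U}_{\mfp}$ for every level $U$ and every $\mfp$.
As $\Pi^{U}$ is free over the normal domain $\mcZ$, we have $\Pi^{U}=\bigcap_{\mfp}\Pi^{U}_{\mfp}$.
Therefore the matrix algebra $\End_{\mcZ}(N)$ acts on $\Pi$, commuting with $G$.
By Morita equivalence, we have
\[
\Pi\cong N\otimes_{\mcZ}\Pi_{0},\qquad\Pi_{0}:=\Hom_{\End_{\mcZ}(N)}(N,\Pi).
\]
This isomorphism is $\mcO$-linear because $\mcO\subset\End_{\mcZ}(N)$.
Since $N\cong\mcO$, the proof is complete.
\end{proof}

\section{Relation to the irreducibility}\label{sec:main}

In positive characteristic, a representation with only scalar endomorphisms need not be irreducible.
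Condition (I) excludes this phenomenon for $i_{P}^{G}\sigma$.

\begin{lem}\label{lem:Schur}
If \textup{(I)} holds and $\End_{G}(i_{P}^{G}\sigma)=k$, then $i_{P}^{G}\sigma$ is irreducible.
\end{lem}

\begin{proof}
Let $\pi$ be a nonzero subrepresentation of $i_{P}^{G}\sigma$.
Then $r_{P}^{G}\pi$ is a nonzero subrepresentation of $r_{P}^{G}i_{P}^{G}\sigma$.
By (P2), it contains ${}^{w}\sigma$ for some $w\in W(M)$.
By (P3), there is a nonzero map $i_{\ol{P}}^{G}({}^{w}\sigma)\to\pi$.
Its source is isomorphic to $i_{P}^{G}\sigma$ by Lemma \ref{lem:Tw} (1).
We thus obtain a nonzero endomorphism of $i_{P}^{G}\sigma$ with image in $\pi$.
It is a scalar, so $\pi=i_{P}^{G}\sigma$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\sigma$ be an irreducible cuspidal $k$-representation of $M$, and let $P\in\mcP(M)$.
The following are equivalent.
\begin{enumerate}
\item The representation $i_{P}^{G}\sigma$ is irreducible.
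\item Condition \textup{(I)} holds and $\Pi_{P}$ descends.
\item Condition \textup{(I)} holds and $\mcZ$ is regular.
\item Conditions \textup{(I)}, \textup{(II)} and \textup{(III)} of Theorem \ref{thm:main-intro} hold.
\end{enumerate}
\end{thm}

\begin{proof}
Proposition \ref{prop:necessary} shows that (1) implies (2).
The converse follows from Proposition \ref{prop:count} and Lemma \ref{lem:Schur}.
Assertions (2) and (3) are equivalent by Propositions \ref{prop:count} and \ref{prop:descent}.
Finally, (3) and (4) are equivalent by Proposition \ref{prop:regular}.
\end{proof}

\section{Examples}\label{sec:examples}

We make Theorem \ref{thm:main} explicit for principal series of split groups, and for arbitrary cuspidal data of $\Sp_{2N}$ and $\SO_{2N+1}$.

\subsection{The case of principal series}\label{subsec:ps}

Let $\G$ be split, let $\bfT$ be a split maximal torus with root system $\Phi$, and let $B$ be a Borel subgroup containing $T$.
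For a smooth character $\chi\colon T\to k^{\times}$, we have $T_{\chi}=T$.
Hence $\Lambda=X_{\ast}(\bfT)$ and $\Lambda^{\vee}=X^{\ast}(\bfT)$.
The elements of $\mcL(T)$ are the Levi subgroups $L_{\alpha}$ with roots $\pm\alpha$, for $\alpha\in\Phi$.
We first recall the known answer in corank one.

\begin{lem}\label{lem:SL2}
Put $\eta:=\chi\circ\alpha^{\vee}$.
Then $i_{B\cap L_{\alpha}}^{L_{\alpha}}\chi$ is irreducible if and only if $\eta\neq\nu^{\pm1}$ and we have either $s_{\alpha}(\chi)\neq\chi$ or $\eta=1$.
\end{lem}

\begin{proof}
A split reductive group of semisimple rank one is the product of a split torus with $\GL_{2}$, $\PGL_{2}$ or $\SL_{2}$ \cite[Chapter 20]{Mil}.
For $\GL_{2}$, and hence for $\PGL_{2}$, the induction is irreducible if and only if $\eta\neq\nu^{\pm1}$ (\cite[Chapter III]{Vig96}; see also \cite{MS}).
For these two groups, $s_{\alpha}(\chi)=\chi$ is equivalent to $\eta=1$, so the assertion holds.

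For $\SL_{2}$, we have $s_{\alpha}(\chi)=\chi$ if and only if $\eta^{2}=1$.
The induction is the restriction of the principal series $\pi:=\eta\times1$ of $\GL_{2}(F)$, so it is reducible if $\eta=\nu^{\pm1}$.
Suppose that $\eta\neq\nu^{\pm1}$.
Then $\pi$ is irreducible, and its restriction to $\SL_{2}(F)$ is semisimple of finite length \cite[Section 4]{HV}.
By (P1), this restriction is irreducible if and only if $\Hom_{T'}(J,\eta)$ is one-dimensional, where $J$ is the Jacquet module of $\pi$ and $T'$ is the diagonal torus of $\SL_{2}(F)$.
The composition factors of $J$ are $\eta\otimes1$ and $1\otimes\eta$, which restrict to $\eta$ and $\eta^{-1}$ on $T'$.

If $\eta^{2}\neq1$, the dimension is one.
If $\eta$ has order two, $J$ is the direct sum of its two distinct factors, and the dimension is two.
If $\eta=1$, then $\nu\neq1$, and so $\ell\neq2$.
In this case $J$ is not semisimple, since $\pi$ has only scalar endomorphisms.
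Thus $\diag(a,d)$ acts on $J$ by a unipotent matrix with off-diagonal entry $\varphi(a/d)$, for a nonzero homomorphism $\varphi\colon F^{\times}\to k$.
On $T'$ this entry is $2\varphi(a)$, so the dimension is one.
\end{proof}

\begin{thm}\label{thm:ps}
The representation $i_{B}^{G}\chi$ is irreducible if and only if conditions \textup{(a)}, \textup{(b)} and \textup{(c)} of Theorem \ref{thm:ps-intro} hold.
\end{thm}

\begin{proof}
By Lemma \ref{lem:SL2}, condition (I) means that (a) holds and that every reflection in $W_{\chi}$ is of the form $s_{\alpha}$ with $\alpha\in\Phi_{\chi}$.
The set $\Phi_{\chi}$ is stable under $W_{\chi}$, and $s_{\alpha}\in W_{\chi}$ for $\alpha\in\Phi_{\chi}$.
Hence $\Phi_{\chi}$ is a root system, and the only reflections in its Weyl group are the $s_{\alpha}$ with $\alpha\in\Phi_{\chi}$.
It follows that (I) and (II) together are equivalent to (a) and (b).

Assume that these conditions hold.
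For $\alpha\in\Phi_{\chi}$, the vector $\beta_{s_{\alpha}}$ is $\pm\alpha$ or $\pm\alpha/2$, because $\langle\alpha,\alpha^{\vee}\rangle=2$.
Thus $Y_{\chi}/\Z\Phi_{\chi}$ is a finite $2$-group, and (III) is equivalent to (c) when $\ell\neq2$.
When $\ell=2$, we have $\nu=1$, so $\Phi_{\chi}$ is empty by (a).
Then both (III) and (c) hold.
We conclude by Theorem \ref{thm:main}.
\end{proof}

For example, the induction of the trivial character to $\SL_{N}(F)$, where $N\geq2$, is irreducible if and only if $N(q-1)\neq0$ in $k$.
For the simply connected group of type $E_{6}$, the condition is $3(q-1)\neq0$.

\begin{cor}\label{cor:lift}
Let $k=\ol{\mathbb{F}}_{\ell}$, and normalize $\ell$-adic induction by a square root of $q$ which lifts the fixed one.
Then $i_{B}^{G}\chi$ is irreducible if and only if the $\ol{\Q}_{\ell}$-representation $i_{B}^{G}\tilde{\chi}$ is irreducible for every smooth character $\tilde{\chi}\colon T\to\ol{\Z}_{\ell}^{\times}$ lifting $\chi$.
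\end{cor}

\begin{proof}
The $\ol{\Z}_{\ell}$-valued functions in $i_{B}^{G}\tilde{\chi}$ form a lattice with reduction $i_{B}^{G}\chi$, whose invariants under each level are finite free.
Hence the ``only if'' part follows from the proof of Lemma \ref{lem:family} (1).

Suppose that $i_{B}^{G}\chi$ is reducible.
By Theorem \ref{thm:ps} over $\ol{\Q}_{\ell}$, it suffices to find a lift violating (a) or (b).
Let $\chi_{0}$ be the Teichm\"uller lift of $\chi$, and let $D$ be the kernel of $\ol{\Z}_{\ell}^{\times}\to k^{\times}$.
We look for a lift of the form $\chi_{0}\xi$, where $\xi$ is an unramified character with values in $D$.

If $\chi\circ\alpha^{\vee}=\nu$, then the quotient of the $\ell$-adic character $\nu$ by $\chi_{0}\circ\alpha^{\vee}$ is unramified with values in $D$.
Since $D$ is divisible, it equals $\xi\circ\alpha^{\vee}$ for some $\xi$, and $\chi_{0}\xi$ violates (a).
If $\chi$ violates (b), then so does $\chi_{0}$.

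Finally, assume that (b) holds and (c) fails; here we argue as in \cite{Ste2}.
Put $X:=\Z\Phi_{\chi}$ and $X':=X^{\ast}(\bfT)\cap X_{\R}$, so that $X'/X$ has an element of order $\ell$.
The group $X'\rtimes W_{\chi}$ permutes the alcoves in $X_{\R}$ of the affine Weyl group $X\rtimes W_{\chi}$, and the stabilizer of an alcove maps isomorphically onto $X'/X$.
Hence there is an element $\omega\in X'\rtimes W_{\chi}$ of order $\ell$ which is not in $X\rtimes W_{\chi}$.
Let $w$ be its linear part, and let $x\in\ell^{-1}X'$ be the barycenter of the orbit of $0$ under $\omega$.
Since $\omega(x)=x$, we have $w(x)-x\in X'\smallsetminus X$.

We define $\xi(\lambda):=\zeta^{\langle\ell x,\lambda\rangle}$ for $\lambda\in X_{\ast}(\bfT)$, where $\zeta\in D$ is a primitive $\ell$-th root of unity, and put $\tilde{\chi}:=\chi_{0}\xi$.
Then $w$ fixes $\tilde{\chi}$.
On the other hand, we have
\[
\Phi_{\tilde{\chi}}=\{\alpha\in\Phi_{\chi}\mid\langle x,\alpha^{\vee}\rangle\in\Z\}.
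\]
The reflections in these roots fix $x$ modulo $X$, whereas $w$ does not.
Therefore $\tilde{\chi}$ violates (b).
\end{proof}

\subsection{The case of $\Sp_{2N}$ and $\SO_{2N+1}$}\label{subsec:classical}

Let $G_{N}$ be $\Sp_{2N}(F)$ or the split group $\SO_{2N+1}(F)$.
A Levi subgroup of $G_{N}$ and an irreducible cuspidal representation of it have the form
\[
M=\GL_{N_{1}}(F)\times\cdots\times\GL_{N_{t}}(F)\times G_{N_{0}},\qquad
\sigma=\rho_{1}\otimes\cdots\otimes\rho_{t}\otimes\sigma_{0}.
\]
We use the customary symbols $\times$ and $\rtimes$ for parabolic induction, and we write $\rho^{\ast}$ for the composite of $\rho$ with $g\mapsto{}^{t}g^{-1}$.

\begin{cor}\label{cor:classical}
For every $\ell\neq p$, the representation $\rho_{1}\times\cdots\times\rho_{t}\rtimes\sigma_{0}$ is irreducible if and only if the representations
\[
\rho_{i}\times\rho_{j},\quad\rho_{i}\times\rho_{j}^{\ast}\quad(1\leq i<j\leq t),\qquad
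\rho_{i}\rtimes\sigma_{0}\quad(1\leq i\leq t)
\]
are all irreducible.
\end{cor}

\begin{proof}
The stated condition is (I).
By Theorem \ref{thm:main}, it is enough to show that $k[\Lambda]^{W}$ is regular.

We have $\Lambda=\bigoplus_{i}\Lambda_{\rho_{i}}$, where each summand has rank one.
The group $W(M)$ consists of the signed permutations of the general linear factors which preserve their sizes.
The sign change at $i$ replaces $\rho_{i}$ with $\rho_{i}^{\ast}$ and preserves the classes of the other factors.
We partition the indices according to the set of isomorphism classes $\{\rho_{i},\rho_{i}^{\ast}\}$.
Then $(\Lambda,W)$ is a product over the parts.
For a part with $r$ elements and a suitable choice of generators of the $\Lambda_{\rho_{i}}$, the corresponding factor of $W$ acts on $\Z^{r}$ as the group of all permutations if $\rho_{i}\not\cong\rho_{i}^{\ast}$, and as the group of all signed permutations otherwise.

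In the former case, the invariants in $k[x_{1}^{\pm1},\ldots,x_{r}^{\pm1}]$ form the polynomial ring in the elementary symmetric functions of the $x_{i}$, with the last one inverted.
In the latter case, they form the polynomial ring in the elementary symmetric functions of the $x_{i}+x_{i}^{-1}$.
The algebra $k[\Lambda]^{W}$ is a tensor product of such rings, hence is regular.
\end{proof}

\end{document}
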